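\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\Om}{\Omega_{\bar X}(\log D)}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Harmonic maps and big cotangent bundles]{Harmonic maps to Euclidean buildings and bigness of the logarithmic cotangent bundle}
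\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth quasi-projective variety has big logarithmic cotangent bundle if it carries a big complex local system with semisimple algebraic monodromy group. More generally, we give a sharp lower bound for the number of algebraically independent logarithmic symmetric differentials in terms of any reductive representation of the fundamental group.
\end{abstract}

\maketitle

\begin{center}
{\sc Table of Contents}
\end{center}
\begin{itemize}
\item[] \S\ref{intro} Introduction \hfill p.~\pageref{intro}
\item[] \S\ref{prelim} Preliminaries \hfill p.~\pageref{prelim}
\item[] \S\ref{pairs} Plurisubharmonic functions on the space of pairs \hfill p.~\pageref{pairs}
\item[] \S\ref{maxrank} Harmonic maps of maximal rank \hfill p.~\pageref{maxrank}
\item[] \S\ref{bigness} Bigness of the logarithmic cotangent bundle \hfill p.~\pageref{bigness}
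\end{itemize}

\section{Introduction}\label{intro}

This paper is about the symmetric differentials that the fundamental group forces on an algebraic variety. Esnault asked whether a projective manifold with infinite fundamental group has a nonzero symmetric differential. Brunebarbe, Klingler and Totaro \cite{BKT} proved this when the group has an infinite linear quotient. The infinite energy harmonic maps of Daskalopoulos and Mese \cite{DaM} led to the quasi-projective version of that result \cite{BDDM}. These theorems produce one symmetric differential. Here we determine how many a reductive local system forces, and find that in the semisimple case the number is as large as the dimension allows.

The following notation is fixed for the whole paper:
\begin{itemize}
\item $\bar X$ is a smooth complex projective variety of dimension $n\geq 1$, $D\subset \bar X$ is a simple normal crossing divisor (possibly empty), and $X=\bar X\setminus D$
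\item $\tilde X$ is the universal cover of $X$ and $\Gamma=\pi_1(X)$
\item $\cS(X)=\bigoplus_{m\geq 0}H^0(\bar X,\Sym^m\Om)$ is the algebra of logarithmic symmetric differentials
\item $\sigma(X)\in\{0,\dots,2n\}$ is the transcendence degree of $\cS(X)$ over $\C$.
\end{itemize}
The bundle $\Om$ is {\it big} if its tautological line bundle is big. Equivalently, $\sigma(X)=2n$. A representation of $\Gamma$ is {\it big}, or generically large, if it has infinite image on the fundamental group of the normalization of every positive dimensional subvariety through a very general point.

Our main result is the following.

\begin{theorem}[Bigness]\label{main}
Let $G$ be a semisimple algebraic group over $\C$. If there is a big representation $\rho:\Gamma\to G(\C)$ with Zariski dense image, then $\Om$ is big.
\end{theorem}

Under this hypothesis $X$ was known to be of log general type, by work of Mok \cite{Mok}, Zuo \cite{Zuo}, Campana--Claudon--Eyssidieux \cite{CCE} and Cadorel--Deng--Yamanoi \cite{CDY}. Bigness of $\Om$ implies log general type \cite{CP}, and it is a much stronger property. For example, a smooth ample hypersurface of dimension $n\geq2$ in an abelian variety is of general type and has a big abelian representation, but $\sigma(X)=n+1<2n$. Bigness of $\Om$ was known for variations of Hodge structure with generically immersive period map \cite{BKT,Br,BC}, and we use that case. For other local systems, the symmetric differentials in \cite{BKT,BDDM} are the coefficients of a characteristic polynomial. These generate an algebra of transcendence degree at most the rank of $G$. To our knowledge Theorem~\ref{main} is new already for projective surfaces.

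For a representation that is not big, let $\sh(\rho)\leq n$ be the dimension of its Shafarevich variety (see \S\ref{fibrations}).

\begin{theorem}[Growth]\label{growth}
Let $H$ be a connected reductive group over $\C$ and let $\rho:\Gamma\to H(\C)$ have Zariski dense image. Let $\rho^{\rm ad}$ be the induced representation in the adjoint group of $H$. Then
\[
\sigma(X)\ \geq\ \sh(\rho)+\sh(\rho^{\rm ad}).
\]
\end{theorem}

The bound is sharp for all values of the two terms: equality holds for suitable $\rho$ on a product of an abelian variety and curves of genus at least two. As one consequence, if $\sigma(X)\leq 3$, then every Zariski dense representation in a semisimple group factors through a curve, after a finite \'etale cover and a modification. This applies to every surface whose logarithmic cotangent bundle is not big.

\begin{corollary}\label{subvarieties}
In Theorem~\ref{main}, let $W\subset X$ be a closed subvariety of positive dimension through a very general point. Then any resolution of $W$ has big logarithmic cotangent bundle.
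\end{corollary}

The new ingredient in the proofs is a theorem about harmonic maps into buildings.

\begin{theorem}[Harmonic maps of maximal rank]\label{building}
Let $K$ be a non-archimedean local field of any characteristic, and let $G$ be a product of split simple adjoint groups over $K$. Let $\tau:\Gamma\to G(K)$ be Zariski dense, unbounded in each simple factor, and with quasi-unipotent local monodromy. Let $u:\tilde X\to\Delta(G)$ be a $\tau$-equivariant pluriharmonic map of logarithmic energy growth into the Bruhat--Tits building. If $\partial u$ has rank $n$ at a general point, then $\Om$ is big.
\end{theorem}

To deduce Theorem~\ref{main}, we use the familiar division into non-archimedean and Hodge theoretic cases, as in \cite{Zuo,Eys,BKT,CDY}. We also use the density theorem of Esnault and Kerz \cite{EK} and the algebraicity of the Katzarkov--Zuo foliation, due to Eyssidieux \cite{Eys} for projective varieties and to Bakker, Brunebarbe and Tsimerman \cite{BBT} in general. We verify the rank hypothesis of Theorem~\ref{building} only in characteristic zero, and we do not treat Esnault's question for non-linear groups.\\

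{\it Summary of the paper}. To describe the method, suppose that $X$ is compact. Uniqueness of harmonic maps into CAT(0) spaces rests on the subharmonicity of the distance between two of them, as in \cite{DaM}. We apply this to the maps $(x,y)\mapsto u(x)$ and $(x,y)\mapsto u(y)$. Their distance is a plurisubharmonic function $\psi$ on the space of pairs
\[
Y=(\tilde X\times\tilde X)/\Gamma ,
\]
which contains $X$ as its diagonal. If $\psi$ is strictly plurisubharmonic at one point, however far from the diagonal, then $L^2$ estimates produce about $m^{2n}$ holomorphic forms on $Y$ that vanish to order $O(m)$ along the diagonal. Their leading Taylor coefficients are twisted symmetric differentials, and there are enough of them to give bigness. This is done in \S\ref{pairs}. The relation between symmetric differentials and holomorphic functions on $Y$ was found by Adachi \cite{Ad} for curves and by Lee and Seo \cite{LS} for ball quotients. The use of $L^2$ estimates on a covering space together with jets along a submanifold goes back to Napier and Ramachandran \cite{NR}.

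The difficulty is that a map into a building is locally flat almost everywhere. So there is no curvature to use, and the missing positivity must come from the corners of $\psi$. For $x$ and $y$ far apart, a suitable version of $\psi$ is a sum of two Busemann functions, and each of these is locally a maximum of pluriharmonic functions. In \S\ref{maxrank} we find a point where $n$ independent corners of a single Busemann function meet. If no such point existed, a maximal configuration of corners would persist along a whole leaf of a holomorphic foliation. Zariski density would then keep $u$ at bounded distance from a fixed point along this leaf, up to a scalar factor, and this violates the maximum principle. In \S\ref{bigness} we deduce the remaining results.

\section{Preliminaries}\label{prelim}

We write $dd^c=\sqrt{-1}\partial\bar\partial$. We fix a Hermitian metric $g$ on $T_{\bar X}(-\log D)$ and denote by $d_g$ the induced distance on $\tilde X$.

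\subsection{Symmetric differentials and fibrations}\label{fibrations}

We regard elements of $\cS(X)$ as functions on the tangent bundle $TX$. The algebra $\cS(X)$ does not depend on $\bar X$. It is functorial for morphisms and unchanged by proper birational morphisms of smooth varieties. If $\hat X\to X$ is a finite \'etale Galois cover, then $\cS(X)$ is the ring of invariants in $\cS(\hat X)$. In particular $\sigma(\hat X)=\sigma(X)$.

Let $\LL\supset\C$ be a subfield that is algebraically closed in $\C(X)$. It defines a dominant rational map, which restricts on a Zariski open set to a topological fibration with smooth connected fibers. Let $\Pi(\LL)\subset\Gamma$ be the image of the fundamental group of a fiber. This is a normal subgroup, and it decreases as $\LL$ increases. The algebraic closure of $\LL$ in the function field of a finite \'etale cover gives a subgroup of finite index in $\Pi(\LL)$. The {\it Shafarevich dimension} $\sh(\rho)$ is the least transcendence degree of a field $\LL$ for which $\rho(\Pi(\LL))$ is finite. If $\rho$ is big, then $\sh(\rho)=n$.

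\begin{definition}
Let $\KK_X$ be the set of $f\in\C(X)$ such that both $f$ and $df$, as rational functions on $TX$, are algebraic over the fraction field of $\cS(X)$. It is a field, algebraically closed in $\C(X)$. We set $\Pi_X=\Pi(\KK_X)$.
\end{definition}

Note that $\Om$ is big if and only if $\KK_X=\C(X)$. For a finite \'etale Galois cover $\hat X\to X$, the field $\KK_{\hat X}$ is Galois stable and its invariants are $\KK_X$. Hence $\Pi_{\hat X}$ has finite index in $\Pi_X$ for every finite \'etale cover.

\begin{theorem}[{\cite{Ko}, \cite[Section 2]{CDY}}]\label{factor}
Let $\rho:\Gamma\to GL_N(\C)$ be a representation. There are a finite \'etale cover $\hat X\to X$, a proper birational morphism $X'\to\hat X$, a dominant morphism $f:X'\to S$ of smooth quasi-projective varieties with connected general fibers, and a big representation $\rho_S$ of $\pi_1(S)$, such that $f^*\rho_S$ is the pullback of $\rho$.
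\end{theorem}

\begin{lemma}\label{descent}
In Theorem~\ref{factor}, if $S$ has big logarithmic cotangent bundle, then $\rho(\Pi_X)$ is finite.
\end{lemma}

\begin{proof}
Since $f^*\cS(S)\subset\cS(X')=\cS(\hat X)$, we have $\C(S)\subset\KK_{\hat X}$. So $\Pi_{\hat X}\subset\Pi(\C(S))\subset\ker\rho$.
\end{proof}

\subsection{Harmonic maps into buildings}

Let $G$ be a split semisimple group over a non-archimedean local field $K$, and let $\tau:\Gamma\to G(K)$ be Zariski dense.

\begin{theorem}[{\cite[Theorem A]{BDDM}, \cite[Theorems A and C]{DeM}}]\label{harmonic}
There is a locally Lipschitz $\tau$-equivariant pluriharmonic map $u:\tilde X\to\Delta(G)$ with the following properties.
\begin{itemize}
\item[(i)] It has logarithmic energy growth. In particular, on any holomorphic punctured disk in $X$ without essential singularity, whose monodromy has translation length $L$, the energy satisfies
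\begin{equation}\label{loggrowth}
E^u[\{r<|z|<\tfrac12\}]\leq \frac{L^2}{2\pi}\log\frac1r+C.
\end{equation}
The pullback of $u$ by a morphism of smooth quasi-projective varieties is again pluriharmonic of logarithmic energy growth.
\item[(ii)] Over a dense Zariski open subset of $X$, the map $u$ locally takes values in an apartment.
\item[(iii)] The components of $\partial u$ in these apartments form a multivalued $1$-form. On a finite ramified cover $\pi$ of $\bar X$ its branches become global sections of $\pi^*\Om$. This multivalued form is the same for all equivariant pluriharmonic maps of logarithmic energy growth.
\end{itemize}
\end{theorem}

By (iii), the rank of $\partial u$ at a general point depends only on $\tau$, so we may take $u$ in Theorem~\ref{building} to be the map of Theorem~\ref{harmonic}.

Let $V$ be a $K$-vector space of dimension $N$ and let $\cB(V)$ be the space of ultrametric norms on $V$. This is a CAT(0) space, the extended building of $GL(V)$. The norms that are diagonal in a given basis $(e_i)$ form an apartment, with Euclidean coordinates $\log\|e_i\|$.

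\begin{lemma}\label{norms}
Assume that $\tau$ has quasi-unipotent local monodromy, and let $V$ be a representation of $G$. There are a continuous equivariant map $x\mapsto\|\cdot\|_x$ from $\tilde X$ to $\cB(V)$, a smooth projective variety $\bar Z$, a Zariski open set $Z\subset\bar Z$ with an \'etale morphism $Z\to X$, and holomorphic $1$-forms $\eta_1,\dots,\eta_N$ on $\bar Z$ with $\sum\eta_i=0$, such that the following hold on $\tilde X$ and on $\tilde Z=Z\times_X\tilde X$.
\begin{itemize}
\item[(a)] Near each point of $\tilde Z$ there are a basis $(e_i)$ of $V$ and pluriharmonic functions $\phi_i$ with $2\partial\phi_i=\eta_i$ and
\[
\Big\|\sum a_ie_i\Big\|_z=\max_i|a_i|e^{\phi_i(z)}.
\]
The $\eta_i$ are obtained by applying the weights of $V$ to $2\partial u$.
\item[(b)] $d(\|\cdot\|_x,\|\cdot\|_y)\leq C\,d_g(x,y)$ for all $x,y\in\tilde X$.
\item[(c)] The norms $\|\cdot\|_z$, $z\in\tilde Z$, lie within bounded distance of a single $\Gamma$-orbit in $\cB(V)$.
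\end{itemize}
\end{lemma}

\begin{proof}
There is an equivariant Lipschitz map $\Delta(G)\to\cB(V)$ that sends each apartment affinely into the apartment of a basis of weight vectors, with linear part given by the weights \cite{La}. Compose it with $u$, and let $\bar Z$ be a log resolution of the cover in Theorem~\ref{harmonic}(iii). This gives (a), with logarithmic forms $\eta_i$ on $\bar Z$. Their sum is zero because $G$ is semisimple. They are sections of the pullback of $\Om$, so they are bounded with respect to $g$, and (b) follows.

Take a small disk transverse to a component of $\bar Z\setminus Z$ at a general point. The monodromy around its puncture is quasi-unipotent, so it has translation length zero. By (\ref{loggrowth}), each $\eta_i$ is square integrable on the disk and therefore has no residue. Thus $\eta_i$ is holomorphic on $\bar Z$. Finally, $Z$ has finite diameter for the path metric of a K\"ahler metric on $\bar Z$, and the $\eta_i$ are bounded in this metric. This gives (c).
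\end{proof}

We call a basis as in (a) {\it adapted}. The lemma remains true when $Z$ is shrunk. The dual norms on $V^*$ have the same properties, with the forms $-\eta_i$.

\subsection{Results from non-abelian Hodge theory}

Let $M_B$ be the affine variety of semisimple complex local systems of a given rank on $X$. Its coordinate ring is generated by traces. A set $\Sigma$ of local systems is {\it absolute $\bar\Q$-constructible} if, for every $\alpha\in\mathrm{Aut}(\C)$, conjugating the associated regular connections by $\alpha$ gives a $\bar\Q$-constructible set of local systems on $X^\alpha$.

\begin{theorem}[{\cite[Theorem 11.1]{BBT}}]\label{KZ}
Let $\Sigma$ be an absolute $\bar\Q$-constructible set of semisimple local systems with quasi-unipotent local monodromy, and let $\nu$ be a non-archimedean valuation of $\bar\Q$. Consider the foliation cut out by the multivalued $1$-forms of the $\nu$-adic pluriharmonic maps of all $\bar\Q$-points of $\Sigma$. Its general leaves are the fibers of a dominant rational map.
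\end{theorem}

\begin{theorem}[{\cite{Mo}, see also \cite[Section 7]{BBT}}]\label{action}
Rescaling the Higgs field defines an action of $\R_{>0}$ on semisimple local systems, with continuous orbits in $M_B$. The action is compatible with tensor operations and with pullback, and preserves unipotence of the local monodromy. Its fixed points are the local systems that underlie polarized complex variations of Hodge structure.
\end{theorem}

\begin{theorem}[\cite{Br,BC}]\label{vhs}
If $X$ carries a polarized complex variation of Hodge structure whose period map is generically immersive, then $\Om$ is big.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{EK}, \cite[Proposition 8.2]{AB}}]\label{density}
Let $G$ be semisimple over $\C$. In $\Hom(\Gamma,G)$, the representations with quasi-unipotent local monodromy are Zariski dense, and those with Zariski dense image form a Zariski open set.
\end{theorem}

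\section{Plurisubharmonic functions on the space of pairs}\label{pairs}

Let $Y=(\tilde X\times\tilde X)/\Gamma$, for the diagonal action. It is a connected covering space of $X\times X$. The image of the diagonal is a closed submanifold $\Delta_X\subset Y$ isomorphic to $X$.

\begin{definition}
A function $\psi$ is {\it strictly supported} at a point $p$ if there are holomorphic coordinates $w$ centered at $p$, a holomorphic function $q$ with $q(0)=0$, and $c>0$ such that
\[
\psi\geq\psi(p)+\re q+c|w|^2\quad\text{near }p.
\]
\end{definition}

This section is devoted to the following criterion.

\begin{theorem}[Criterion for bigness]\label{criterion}
Let $\psi$ be a continuous plurisubharmonic function on $Y$. Assume:
\begin{itemize}
\item[(A)] $\psi$ is strictly supported at some point $p\in Y$.
\item[(B)] $\psi$ is bounded above on $\{[x,y]:d_g(x,y)\leq1\}$.
\end{itemize}
Then $\Om$ is big.
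\end{theorem}

We first normalize $\psi$. On a small ball around $p$, replace it by
\[
\max\big(\psi,\ \psi(p)+\re q+\tfrac c2|w|^2+\delta\big).
\]
For small $\delta>0$ this agrees with $\psi$ near the boundary of the ball, and it is smooth and strictly plurisubharmonic near $p$. Choose an affine open set $X_0\subset X$ such that the preimage $Y_0\subset Y$ of $X_0\times X_0$ contains $p$. Then $Y_0$ is Stein. After rescaling $w$, we may assume that $\psi$ is smooth and strictly plurisubharmonic near the ball $\{|w|\leq3\}$, and that this ball lies in $Y_0$. Let $\chi$ be a cutoff function supported in $\{|w|<3\}$ and equal to $1$ on $\{|w|\leq2\}$. After multiplying $\psi$ by a constant, the function
\[
\varphi=\psi+\chi\log|w|^2
\]
is plurisubharmonic on $Y$, and $dd^c\varphi\geq dd^c|w|^2$ on $\{|w|<3\}$.

Let $H_m$ be the space of holomorphic $2n$-forms $s$ on $Y$ with
\[
\|s\|_m^2=\int_Y|s|^2e^{-(m+2n)\psi}<\infty,
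\]
where $|s|^2$ is the positive measure defined by $s\wedge\bar s$. Put $B=\{|w|\leq1\}$ and $dw=dw_1\wedge\dots\wedge dw_{2n}$. In this section $C$ denotes constants that do not depend on $m\geq1$.

\begin{lemma}\label{jets}
There is a linear map $P\mapsto s_P$ from the polynomials in $w$ of degree at most $m$ to $H_m$ such that
\[
s_P=\big(P+O(|w|^{m+1})\big)\,dw\quad\text{and}\quad\|s_P\|_m\leq C^m\sup_B|P|.
\]
\end{lemma}

\begin{proof}
Let $\chi_1$ be a cutoff function supported in $\{|w|<2\}$ and equal to $1$ on $B$. The form $\alpha=\bar\partial(\chi_1P\,dw)$ is supported in $\{1\leq|w|\leq2\}$. There $\varphi$ is bounded and strictly plurisubharmonic, and $|P|\leq2^m\sup_B|P|$. By the $L^2$ estimate for $(2n,1)$-forms \cite[Th\'eor\`eme 5.1]{Dem}, the minimal solution of $\bar\partial\beta=\alpha$ on $Y_0$ satisfies
\[
\int_{Y_0}|\beta|^2e^{-(m+2n)\varphi}\leq C^m\sup_B|P|^2.
\]
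It depends linearly on $P$. It is holomorphic near $p$, and the pole of $\varphi$ forces it to vanish to order at least $m+1$ at $p$. Set $s_P=\chi_1P\,dw-\beta$. Since $\varphi\leq\psi+C$, the norm bound holds. The form $s_P$ is locally square integrable on $Y$, so it extends holomorphically across the analytic set $Y\setminus Y_0$.
\end{proof}

\begin{lemma}\label{order}
There is an integer $M$, independent of $m$, such that $s_P$ vanishes to order less than $Mm$ along $\Delta_X$ whenever $P\neq0$.
\end{lemma}

\begin{proof}
Fix a point of $\Delta_X$ and join it to $B$ by a finite chain of coordinate balls. Measure $2n$-forms with a fixed Hermitian metric. By the Schwarz lemma and the three circles theorem along the chain, there are a compact set $Q\subset Y$ and $\theta\in(0,1)$ such that
\[
\sup_B|s|\leq C\theta^j\sup_Q|s|
\]
for every holomorphic form $s$ that vanishes to order $j$ at the chosen point. Since $\psi$ is bounded near $Q$, the mean value inequality gives $\sup_Q|s|\leq C^m\|s\|_m$. Each homogeneous part of $P$ is a homogeneous part of the Taylor series of $s_P$, so $\sup_B|P|\leq C(m+1)\sup_B|s_P|$. If $s_P$ vanishes to order $Mm$ along $\Delta_X$, then Lemma~\ref{jets} gives
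\[
\sup_B|P|\leq(C\theta^M)^m\sup_B|P|.
\]
Choose $M$ with $C\theta^M<1$.
\end{proof}

Let $L=\mathcal O(2K_{\bar X}+2D)$. If $s\in H_m$ vanishes to order at least $j$ along $\Delta_X$, its Taylor term of order $j$ is a holomorphic section of $\Sym^j\Omega_X\otimes K_X^{\otimes2}$ on $X$.

\begin{lemma}\label{extend}
This section extends to a section of $\Sym^j\Om\otimes L$ on $\bar X$.
\end{lemma}

\begin{proof}
Take coordinates $z$ on a small polydisk $U\subset\bar X$ with $D\cap U=\{z_1\cdots z_l=0\}$. For $z\in U\setminus D$ and $t\in\C^n$ with $|t|<\epsilon$, set
\[
z\cdot t=(z_1e^{t_1},\dots,z_le^{t_l},z_{l+1}+t_{l+1},\dots,z_n+t_n).
\]
Lifting the path $r\mapsto z\cdot(rt)$, $0\leq r\leq1$, gives an open embedding $(z,t)\mapsto[\tilde z,\widetilde{z\cdot t}]$ into $Y$, in which $\Delta_X=\{t=0\}$. The path has $g$-length at most $C|t|$. So for small $\epsilon$, assumption (B) bounds $\psi$ from above on the image. Write
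\[
s=F(z,t)\,\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_l}\wedge dt_1\wedge\dots\wedge dt_n.
\]
Then $F$ is square integrable, so it extends holomorphically across $D$. Along $\Delta_X$, the conormal vectors $dt_1,\dots,dt_n$ correspond to the standard frame of $\Om$. The lemma follows by taking the part of $F$ of degree $j$ in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Filter the space of forms $s_P$ by the order of vanishing along $\Delta_X$. By Lemmas~\ref{order} and~\ref{extend},
\[
\sum_{j<Mm}h^0\big(\bar X,\Sym^j\Om\otimes L\big)\geq\binom{m+2n}{2n}\geq\frac{m^{2n}}{(2n)!}.
\]
The projectivization of $\Om$ has dimension $2n-1$, so twisting by the fixed line bundle $L$ changes the $j$-th term by $O(j^{2n-2})$. Hence
\[
\limsup_{j\to\infty}\,j^{1-2n}\,h^0(\bar X,\Sym^j\Om)>0,
\]
which means that $\Om$ is big.
\end{proof}

\section{Harmonic maps of maximal rank}\label{maxrank}

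In this section we prove Theorem~\ref{building}. We keep its hypotheses, write $G=G_1\times\dots\times G_k$, and let $\Gamma$ act on representations of $G$ through $\tau$. An endomorphism is {\it proximal} if it has a unique eigenvalue of maximal absolute value and this eigenvalue is simple.

\begin{lemma}\label{proximal}
There is an absolutely irreducible representation $V$ of $G$, nontrivial on each $G_i$, on which some $\gamma_0\in\Gamma$ is proximal.
\end{lemma}

\begin{proof}
Let $W_i$ be a nontrivial irreducible representation of $G_i$. It is absolutely irreducible because $G_i$ is split. A subset of $\Gamma$ that is bounded on $W_i$ lies in finitely many cosets of the stabilizer of a lattice, and this stabilizer has infinite index. By B.~H.~Neumann's lemma, finitely many cosets of subgroups of infinite index cannot cover a group. So there is a sequence $\gamma_j$ whose norm tends to infinity on every $W_i$.

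After scaling and passing to a subsequence, $\gamma_j$ converges on $W_i$ to a nonzero endomorphism $\pi_i$. By Burnside's theorem and Zariski density in the connected group $G$, some $\gamma\in\Gamma$ satisfies $\tr(\pi_i\gamma)\neq0$ for all $i$. For large $j$, the element $\gamma_0=\gamma_j\gamma$ then has spectral radius greater than $1$ on every $W_i$.

Let $r_i$ be the number of its eigenvalues of maximal absolute value on $W_i$. Then $\gamma_0$ is proximal on $\Lambda^{r_i}W_i$. Let $V_i$ be the composition factor that contains the top eigenvalue. It is nontrivial, since this eigenvalue has absolute value greater than $1$. Take $V=V_1\otimes\dots\otimes V_k$.
\end{proof}

Fix such $V$ and $\gamma_0$, and apply Lemma~\ref{norms}. The weights of $V$ span the rational character space of a maximal torus. So the rank hypothesis says that
\[
\omega=\sqrt{-1}\sum_{i=1}^N\eta_i\wedge\bar\eta_i
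\]
is positive definite at a general point of $\bar Z$. Let $v_0$ be the top eigenvector of $\gamma_0$, and set
\[
\cL=K^\times\,\Gamma v_0\subset V,\qquad h_v(x)=\log\|v\|_x\quad(v\neq0).
\]
The function $h_v$ is the pullback of a Busemann function on $\cB(V)$, up to a positive factor. The main step is the following.

\begin{theorem}\label{corner}
For some $v\in\cL$, the function $h_v$ is strictly supported at some point of $\tilde X$.
\end{theorem}

The next five lemmas prepare its proof.

\begin{lemma}\label{span}
Every neighborhood of a vector $v\in\cL$ contains a basis of $V$ consisting of vectors in $\cL$.
\end{lemma}

\begin{proof}
The vector $v$ is the top eigenvector of a conjugate $\gamma$ of $\gamma_0$. If $\lambda$ is the eigenvalue, then $\lambda^{-j}\gamma^j\to v\otimes\ell$ for some $\ell\in V^*$. Since $G$ is connected and $V$ is irreducible, $\cL$ does not lie in a union of two hyperplanes. So $\cL$ contains a basis $w_1,\dots,w_N$ with $\ell(w_i)=1$ for all $i$. The vectors $\lambda^{-j}\gamma^jw_i$ form a basis in $\cL$, and each tends to $v$.
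\end{proof}

Let $\Xi$ be the set of distinct forms among $\eta_1,\dots,\eta_N$. For a nonempty subset $I\subset\Xi$, let $r(I)$ be the generic rank of the forms $\eta-\eta'$ with $\eta,\eta'\in I$.

\begin{lemma}\label{barrier}
After shrinking $Z$, the form $\omega$ is positive definite on $Z$, each rank $r(I)$ is attained at every point of $Z$, and there is a continuous function $\varpi$ on $Z$ that tends to $-\infty$ at infinity and satisfies $dd^c\varpi\geq-\frac14\omega$.
\end{lemma}

\begin{proof}
The form $\omega$ is smooth, closed and semipositive on $\bar Z$, and $\int\omega^n>0$. By \cite[Theorems 2.12 and 3.2]{DP}, its class contains a K\"ahler current $\omega+dd^c\varpi_0$ with analytic singularities. Let $E$ be a divisor that contains $\bar Z\setminus Z$, the poles of $\varpi_0$, and the loci where $\omega$ degenerates or one of the ranks drops. Let $s_E$ be its defining section, measured with a smooth metric. Replace $Z$ by $\bar Z\setminus E$, and take $\varpi=\frac14(\varpi_0+\delta\log|s_E|^2)$ with $\delta>0$ small.
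\end{proof}

The closed forms $\eta-\eta'$, for $\eta,\eta'\in I$, now define a nonsingular holomorphic foliation $\cF_I$ of $Z$ of codimension $r(I)$. For $z\in\tilde Z$ and $v=\sum a_ie_i\neq0$, written in a basis adapted near $z$, define the {\it active set}
\[
I(z,v)=\{\eta_i:\ |a_i|e^{\phi_i(z)}=\|v\|_z\}\subset\Xi.
\]

\begin{lemma}\label{active}
The set $I=I(z,v)$ does not depend on the adapted basis, and $I(\gamma z,\gamma v)=I(z,v)$ for $\gamma\in\Gamma$. Moreover:
\begin{itemize}
\item[(i)] For $z'$ near $z$, we have $h_v(z')=h_v(z)+\max_{\eta\in I}\re\int_z^{z'}\eta$, and $I(z',v)$ is the set of those $\eta\in I$ that attain this maximum.
\item[(ii)] If $\|v'-v\|_z<\|v\|_z$, then $h_{v'}(z)=h_v(z)$ and $I(z,v')=I$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e'_j=\sum_ib_{ij}e_i$ be another adapted basis, with functions $\phi_j'$, and write $v=\sum a_j'e_j'$. Near $z$ we have $\phi'_j\geq\log|b_{ij}|+\phi_i$. Both sides are pluriharmonic when $b_{ij}\neq0$, so equality at $z$ forces $\partial\phi_j'=\partial\phi_i$.

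Suppose that $|a_i|e^{\phi_i(z)}=\|v\|_z$. Since $a_i=\sum_jb_{ij}a_j'$, there is an index $j$ with
\[
\|v\|_z\leq|a'_j||b_{ij}|e^{\phi_i(z)}\leq|a_j'|e^{\phi'_j(z)}\leq\|v\|_z.
\]
Equality holds throughout, so $\eta_i=2\partial\phi'_j$ is also active for the second basis. By symmetry the two active sets agree. Invariance under $\Gamma$ follows. Statements (i) and (ii) are read off from Lemma~\ref{norms}(a).
\end{proof}

Let $s$ be the maximum of $r(I(z,v))$ over $z\in\tilde Z$ and $v\in\cL$. Call a pair $(z,v)$ {\it maximal} if it attains this maximum. For a maximal pair, let $M(z,v)$ be the leaf of $\cF_{I(z,v)}$ through $z$ in $\tilde Z$. It is a connected complex manifold of dimension $n-s$. Define also
\[
O(z,v)=\{v'\in\cL:\ h_{v'}(z)=h_v(z),\ I(z,v')=I(z,v)\}.
\]

\begin{lemma}[Persistence of corners]\label{persist}
Let $(z,v)$ be maximal, $I=I(z,v)$ and $M=M(z,v)$. For every $z'\in M$ we have
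\[
I(z',v)=I\quad\text{and}\quad O(z',v)=O(z,v).
\]
Furthermore, $dh_v=\re\eta$ along $M$ for each $\eta\in I$.
\end{lemma}

\begin{proof}
The forms in $I$ agree along $M$. By Lemma~\ref{active}(i), the set of $z'\in M$ with $I(z',v)=I$ is open in $M$, and $dh_v=\re\eta$ along $M$ on this set.

Let $z'$ be a limit point of this set in $M$, and put $I'=I(z',v)$. Then $I\subset I'$ by Lemma~\ref{active}(i). By maximality $r(I')=r(I)$, so $\cF_{I'}=\cF_I$. Hence $I(\cdot,v)=I'$ on a neighborhood of $z'$ in $M$, and therefore $I'=I$. The set is thus open and closed, and equals $M$.

If $v'\in O(z,v)$, then $(z,v')$ is maximal with the same active set. So $I(\cdot,v')=I$ and $h_{v'}=h_v$ on all of $M$. This gives $O(z,v)\subset O(z',v)$, and the reverse inclusion follows by symmetry.
\end{proof}

The set $O(z,v)$ is bounded, and it spans $V$ by Lemma~\ref{active}(ii) and Lemma~\ref{span}. It therefore generates a lattice $\Lambda$ over the ring of integers of $K$. Let $\|w\|_\Lambda=\inf\{|a|:w\in a\Lambda\}$. For a maximal pair we define
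\[
\Phi(z,v)=d^2\big(e^{-h_v(z)}\|\cdot\|_z,\ \|\cdot\|_\Lambda\big).
\]

\begin{lemma}\label{Phi}
The function $\Phi$ is bounded on the set of maximal pairs. For each maximal pair $(z,v)$, we have $dd^c\Phi(\cdot,v)\geq\frac12\omega$ on $M(z,v)$.
\end{lemma}

\begin{proof}
The function $\Phi$ is invariant under $\Gamma$ and under scaling $v$ by $K^\times$. Fix a norm $\|\cdot\|_0$. By Lemma~\ref{norms}(c), it is enough to bound $\Phi$ when
\[
A^{-1}\|\cdot\|_0\leq\|\cdot\|_z\leq A\|\cdot\|_0\quad\text{and}\quad1\leq\|v\|_0\leq A,
\]
for a fixed constant $A$. In that case $\Lambda\subset\{\|\cdot\|_0\leq A^3\}$. By Lemma~\ref{active}(ii), $\Lambda$ contains
\[
\cL\cap\{v':\ \|v'-v\|_0<A^{-2}\}.
\]
Since $K$ is locally compact and the norm is ultrametric, only finitely many balls occur here as $v$ varies. In each of them $\cL$ spans $V$, by Lemma~\ref{span}. So $\Lambda$ contains a ball around the origin of a fixed radius. Thus both norms in the definition of $\Phi$ lie within a bounded distance of $\|\cdot\|_0$.

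Now restrict to $M=M(z,v)$ and fix $\eta\in I(z,v)$. By Lemma~\ref{persist}, the lattice $\Lambda$ is constant along $M$ and $h_v$ is pluriharmonic on $M$. Locally on $M$, the norm $e^{-h_v}\|\cdot\|$ stays in one apartment and has the pluriharmonic coordinates $\phi_i-h_v$. By the CAT(0) inequality, the difference between $d^2(\cdot,\|\cdot\|_\Lambda)$ and the sum of the squares of the coordinates is convex on this apartment. Therefore, on $M$,
\[
dd^c\Phi\geq dd^c\sum_i(\phi_i-h_v)^2=\frac{\sqrt{-1}}2\sum_i(\eta_i-\eta)\wedge\overline{(\eta_i-\eta)}\geq\frac12\,\omega.
\]
The last inequality holds because $\sum\eta_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{corner}]
We claim that $s=n$. Suppose that $s<n$, and let $T$ be the supremum of $\Phi(z,v)+\varpi(z)$ over all maximal pairs. It is finite by Lemmas~\ref{barrier} and~\ref{Phi}. By the same lemmas, the maximal pairs with $\Phi+\varpi>T-1$ lie over a compact set $Q\subset Z$.

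There are only finitely many foliations $\cF_I$, and $\omega$ is positive definite on $Z$. Hence there is $\kappa>0$ with the following property. For each maximal pair $(z,v)$ over $Q$, there is a holomorphic disk $c:\bar\D\to M(z,v)$ with $c(0)=z$ and $c^*\omega\geq4\kappa\,dd^c|t|^2$. The function
\[
\Phi(c(t),v)+\varpi(c(t))-\kappa|t|^2
\]
is then subharmonic. So at some boundary point of the disk, $\Phi+\varpi$ exceeds its value at the center by at least $\kappa$. All the pairs $(c(t),v)$ are maximal by Lemma~\ref{persist}. Starting from a pair with $\Phi+\varpi>T-\min(1,\kappa)$, we contradict the definition of $T$. This proves the claim.

Take a maximal pair $(z,v)$ and forms $\eta^0,\dots,\eta^n\in I(z,v)$ such that the functions $w_j=\int_z(\eta^j-\eta^0)$, $1\leq j\leq n$, are coordinates near $z$. By Lemma~\ref{active}(i),
\[
h_v\geq h_v(z)+\re\int_z\eta^0+\max(0,\re w_1,\dots,\re w_n).
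\]
There is $c>0$ such that
\[
\max(0,\xi_1,\dots,\xi_n)\geq\frac{\xi_1+\dots+\xi_n}{n+1}+c|\xi|\quad\text{for all }\xi\in\R^n.
\]
For small $w$ we also have $|\re w|\geq|\re w|^2=\frac12|w|^2+\frac12\re\sum w_j^2$. So $h_v$ is strictly supported at $z$. The map $\tilde Z\to\tilde X$ is a local biholomorphism, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{building}]
For $A\in\mathrm{End}(V)$, let $\|A\|_{x,y}=\sup_{w\neq0}\|Aw\|_x/\|w\|_y$, and define
\[
\psi(x,y)=\log\|\mathrm{Id}\|_{x,y}.
\]
This is a continuous function on $Y$. It is at most $d(\|\cdot\|_x,\|\cdot\|_y)$, so Lemma~\ref{norms}(b) gives assumption (B) of Theorem~\ref{criterion}.

Suppose that $x$ and $y$ lie in the image of $\tilde Z$. Take bases $(e_i)$ and $(e_j')$ adapted near these points, and write $e'_j=\sum_ib_{ij}e_i$. Then
\[
\psi(x,y)=\max_{i,j}\big(\log|b_{ij}|+\phi_i(x)-\phi'_j(y)\big).
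\]
So $\psi$ is plurisubharmonic outside a proper analytic subset. Being continuous, it is plurisubharmonic on $Y$.

It remains to verify (A). Let $\lambda$ be the top eigenvalue of $\gamma_0$, so that $\lambda^{-j}\gamma_0^j\to v_0\otimes\ell_0$ for some $\ell_0\in V^*$. The element $\gamma_0^{-1}$ is proximal on $V^*$ with top eigenvector $\ell_0$. Apply Theorem~\ref{corner} to $V$, and to $V^*$ with the dual norms. We obtain $v=\gamma v_0$ and $\ell=\ell_0\circ\gamma'$, with $\gamma,\gamma'\in\Gamma$, such that $\log\|v\|_x$ is strictly supported at a point $x_0$ and $\log\|\ell\|_y$ is strictly supported at a point $y_0$.

Put $\gamma_j=\gamma\gamma_0^j\gamma'$. Then $\lambda^{-j}\gamma_j\to v\otimes\ell$. For large $j$ and $(x,y)$ near $(x_0,y_0)$, equivariance and the ultrametric inequality give the exact formula
\[
\psi(x,\gamma_jy)=\log\|\gamma_j\|_{x,y}=j\log|\lambda|+\log\|v\|_x+\log\|\ell\|_y.
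\]
Hence $\psi$ is strictly supported at $[x_0,\gamma_jy_0]$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{Bigness of the logarithmic cotangent bundle}\label{bigness}

In this section we prove Theorems~\ref{main} and~\ref{growth}. Both follow from a statement about the subgroup $\Pi_X$ of \S\ref{fibrations}.

\begin{theorem}\label{kill}
Let $G$ be a simple adjoint group over $\C$. Every Zariski dense representation $\rho:\Gamma\to G(\C)$ is trivial on $\Pi_X$.
\end{theorem}

We give $G$ its split structure over $\Q$. A normal subgroup of a Zariski dense subgroup of $G$ is either trivial or Zariski dense. So it is enough to show that $\rho(\Pi_X)$ is finite, and we may pass to finite \'etale covers.

Let $\Sigma\subset M_B$ be the set of local systems $\Ad\rho$, where $\rho:\Gamma\to G(\C)$ is Zariski dense and has unipotent local monodromy. By Theorem~\ref{density}, it is constructible and defined over $\Q$. Membership in $\Sigma$ depends only on the algebraic monodromy group and on the unipotence of the local monodromy. Conjugation of regular connections by an automorphism of $\C$ is a tensor equivalence that preserves nilpotence of residues. It therefore carries $\Sigma$ to the corresponding set for the conjugate variety. Thus $\Sigma$ is absolute $\bar\Q$-constructible. For the same reason, Theorem~\ref{action} shows that $\Sigma$ is stable under $\R_{>0}$.

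\begin{lemma}\label{unbounded}
Let $\tau_1:\Gamma\to G(\bar\Q)$ represent a point of $\Sigma$. If $\tau_1$ is unbounded at some non-archimedean valuation $\nu$, then it is trivial on $\Pi_X$.
\end{lemma}

\begin{proof}
Let $\cF$ be the foliation of Theorem~\ref{KZ} for $\Sigma$ and $\nu$, and let $s$ be its codimension. Bounded representations contribute no forms. So $\cF$ is cut out by finitely many $\nu$-unbounded points $\tau_1,\dots,\tau_k$ of $\Sigma$, and we include the given one among them. We may assume that no two differ by an automorphism of $G$. By Goursat's lemma, $\tau=(\tau_1,\dots,\tau_k)$ is then Zariski dense in $G^k$. It takes values in $G^k(K)$ for a local field $K$, and its pluriharmonic map $u$ has rank $s$.

By Theorem~\ref{KZ}, the general leaves of $\cF$ are the fibers defined by a field $\LL$ of transcendence degree $s$. The map $u$ is constant along them, so each $\tau_i(\Pi(\LL))$ fixes a point of the building. We claim that $\tau_i(\Pi(\LL))$ is trivial. Otherwise it is Zariski dense and fixes no point at infinity. Its fixed set is then nonempty, bounded and $\Gamma$-invariant, which contradicts the unboundedness of $\tau_i$.

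Apply Theorem~\ref{factor} to $\tau$, obtaining $f:X'\to S$ and a big representation $\tau_S$. Since $\tau$ is trivial on the general leaves of $\cF$ and $\tau_S$ is big, $f$ contracts these leaves. Hence $\dim S\leq s$. The representation $\tau_S$ is Zariski dense and unbounded in each factor. Its local monodromy is quasi-unipotent, because each boundary divisor of $S$ is dominated by a boundary divisor of some compactification of $X'$.

By Theorem~\ref{harmonic}(i) and (iii), the multivalued forms of $\tau_S$ and of $\tau$ have the same pullback to $X'$. So the pluriharmonic map of $\tau_S$ has rank $s$, and $s=\dim S$. By Theorem~\ref{building}, $S$ has big logarithmic cotangent bundle. Now apply Lemma~\ref{descent}.
\end{proof}

\begin{lemma}\label{unipotent}
Every local system $V\in\Sigma$ is trivial on $\Pi_X$.
\end{lemma}

\begin{proof}
Suppose first that $V$ lies on a positive dimensional component $\Sigma_1$ of the Zariski closure of $\Sigma$. Some trace function $t$ is nonconstant on $\Sigma_1$. Fix a non-archimedean valuation $\nu$. The $\bar\Q$-points of $\Sigma\cap\Sigma_1$ with $|t|_\nu>1$ are Zariski dense in $\Sigma_1$, and they are trivial on $\Pi_X$ by Lemma~\ref{unbounded}. Hence every element of $\Pi_X$ has trace $\dim G$ on $V$. The restriction of $V$ to the normal subgroup $\Pi_X$ is semisimple, so it is trivial.

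Otherwise $V$ is an isolated point of the closure of $\Sigma$. It is then defined over a number field, and its Galois conjugates are also isolated. If some trace of $V$ is not an algebraic integer, we conclude by Lemma~\ref{unbounded}.

Assume finally that all traces are algebraic integers. Since $V$ is absolutely irreducible, it preserves a lattice over the ring of integers. The sum $W$ of its conjugates under all complex embeddings of the number field therefore has discrete monodromy. Each summand is isolated in $\Sigma$, so it is fixed by $\R_{>0}$.

Apply Theorem~\ref{factor} to $W$, obtaining $f:X'\to S$ and a big local system $W_S$. As $f$ is surjective on fundamental groups, $W_S$ is also fixed by $\R_{>0}$. By Theorem~\ref{action}, it underlies a polarized variation of Hodge structure, with discrete monodromy. Its period map extends to a proper map on a partial compactification of $S$ \cite[\S9]{Gr}. The fibers of the period map are thus algebraic, and the monodromy on them is finite. Since $W_S$ is big, the period map is generically immersive. Theorem~\ref{vhs} and Lemma~\ref{descent} finish the proof.
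\end{proof}

\begin{proof}[Proof of Theorem~\ref{kill}]
If $\rho$ has quasi-unipotent local monodromy, pass to the finite cover given by a neat subgroup of its image. The local monodromy becomes unipotent, and Lemma~\ref{unipotent} applies. In general, Theorem~\ref{density} shows that $\rho$ lies in the Zariski closure of the set of Zariski dense representations with quasi-unipotent local monodromy. Triviality on $\Pi_X$ is a Zariski closed condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Apply Theorem~\ref{kill} to each simple factor of the adjoint group. This shows that $\rho^{\rm ad}$ is trivial on $\Pi_X$. So the transcendence degree $d$ of $\KK_X$ is at least $\sh(\rho^{\rm ad})$.

Let $a:X\to A$ be the quasi-Albanese map. Let $\LL$ be the algebraic closure in $\C(X)$ of the field generated by $\KK_X$ and the functions on $a(X)$, and let $e$ be its transcendence degree. The group $\Pi(\LL)$ lies in $\Pi_X$ and has finite image in $H_1(X,\mathbb Z)$. The map $H\to H^{\rm ad}\times H/[H,H]$ has finite kernel, so $\rho(\Pi(\LL))$ is finite. Hence $e\geq\sh(\rho)$.

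Choose a transcendence basis $f_1,\dots,f_d$ of $\KK_X$. There are logarithmic $1$-forms $\theta_1,\dots,\theta_{e-d}$, pulled back from $A$, such that the $df_i$ and $\theta_j$ are linearly independent at a general point. The $d+e$ functions $f_i$, $df_i$, $\theta_j$ on $TX$ are then algebraically independent. All of them are algebraic over the fraction field of $\cS(X)$. Therefore $\sigma(X)\geq d+e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The center of $G$ is finite, so $\sh(\rho^{\rm ad})=\sh(\rho)=n$. Theorem~\ref{growth} gives $\sigma(X)=2n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{subvarieties}]
The smooth loci of the subvarieties of $X$ fall into countably many topologically locally trivial algebraic families. A subvariety $W$ through a very general point belongs to a family whose total space dominates $X$. The fundamental group of this total space has image of finite index in $\Gamma$, and it contains the image of $\pi_1(W_{\rm reg})$ as a normal subgroup.

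Let $W'$ be a resolution of $W$. It follows that the Zariski closure of $\rho(\pi_1(W'))$ is normal in $G$, so its identity component is semisimple. The restriction of $\rho$ to $W'$ is big, since a very general point of $W$ is very general in $X$. Apply Theorem~\ref{main} to a finite \'etale cover of $W'$, and recall that $\sigma$ is invariant under such covers.
\end{proof}

\end{document}
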